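# Energy inequalities suffice for vacuum gluing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that matter can be removed from the Einstein constraint equations without any smallness, symmetry or genericity assumption. Initial data satisfying the dominant energy condition, strictly at one point, are weak limits of smooth vacuum data with the same vacuum exterior. On a null hypersurface, positivity of the tangential Ricci tensor suffices for smooth vacuum gluing. As an application, smooth vacuum collapse can form any subextremal Kerr black hole and then turn it, in finite time, into any Kerr black hole of larger area, including an extremal one.

## 1. Results

Delay [D] constructs potentials for TT tensors and for the linearised constraints on special backgrounds. They produce compactly supported solutions, which are the linear ingredient of gluing. The underlying question is nonlinear: when can two vacuum regions be joined through vacuum? We reduce this question to an inequality, on arbitrary backgrounds.

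### Spacelike hypersurfaces

For initial data $(g,k)$ put
$$2\mu=R_g-|k|^2+(\operatorname{tr}k)^2,\qquad J=\operatorname{div}\big(k-(\operatorname{tr}k)g\big).$$
We say that $(g_j,k_j)$ converges *weakly* to $(g,k)$ if $g_j\to g$ locally uniformly and $(\partial g_j,k_j)\to(\partial g,k)$ weak-$*$ in $L^\infty_{\rm loc}$.

**Theorem 1.** *Let $(M,g,k)$ be smooth initial data of dimension $n\ge3$.*

*(a) Let $\Omega\subset M$ be a connected, relatively compact open set with smooth, possibly empty, boundary. Suppose that the data are vacuum outside $\Omega$, and that $\mu\ge|J|$ in $\Omega$ with strict inequality at some point. Then $(g,k)$ is a weak limit of smooth vacuum data equal to $(g,k)$ outside $\Omega$.*

*(b) Conversely, if $(g,k)$ is a weak limit of smooth vacuum data, then $\mu\ge|J|$.*

For example, take $k=0$ and $g=(1-2m(r)/r)^{-1}dr^2+r^2g_{S^2}$ with $m(r)$ nondecreasing. It follows that a flat ball of radius $r_0$ can be glued in vacuum to the region $r\ge r_1$ of the Schwarzschild data of mass $m>0$ whenever $r_1>\max(r_0,2m)$.

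### Null hypersurfaces

From now on spacetimes have dimension four. Consider a spacelike sphere with future null normals $L$ (outgoing) and $\underline L$, where $\mathbf g(L,\underline L)=-1$. Its *sphere data* are $\mathsf s=(\gamma,\chi,\omega,\underline\chi)$. Here $\gamma$ is the induced metric, $\chi$ and $\underline\chi$ are the null second fundamental forms, and $\omega=-\mathbf g(\nabla_\cdot L,\underline L)$. We use the $C^\infty$ topology, and identify data related by a constant boost $(\chi,\underline\chi)\mapsto(c\chi,\underline\chi/c)$, $c>0$.

Write $\mathsf s_0\prec\mathsf s_1$ if these are the data at the past and future ends of a null hypersurface $N\cong[v_0,v_1]\times S^2$, in some Lorentzian manifold, such that
$$\operatorname{Ric}|_{TN}\ \text{ is positive definite}.$$
Finite concatenations of such hypersurfaces are allowed.

**Theorem 2.** *Let $x_*$ be smooth vacuum data on a neighbourhood of a compact 3-manifold $B$ whose boundary is a sphere with data $\mathsf s_0$. Let $N_1$ be a compact null segment in a smooth vacuum spacetime, whose past end is a sphere with data $\mathsf s_1$. If $\mathsf s_0\prec\mathsf s_1$, there is a $C^\infty$ vacuum spacetime containing:*

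1. *a spacelike copy of $B$, whose data equal $x_*$ outside any prescribed collar of $\partial B$ and are arbitrarily $C^1\times C^0$-close to $x_*$;*
2. *an isometric copy of a past one-sided neighbourhood of $N_1$;*
3. *a smooth outgoing null hypersurface from $\partial B$ which continues as $N_1$.*

*Conversely, if two spheres bound a null segment in a vacuum spacetime, then $\mathsf s_0$ is a limit of data $\mathsf s\prec\mathsf s_1$.*

### Black holes

Let $A(m,a)=8\pi m\big(m+\sqrt{m^2-a^2}\big)$ be the area of the Kerr horizon.

**Theorem 3.** *Let $0\le a_1<m_1$ and $0\le a_2\le m_2$, with $A(m_1,a_1)<A(m_2,a_2)$. There are complete $C^\infty$ vacuum data on $\Sigma_0\cong\mathbb R^3$, equal to a Boyer–Lindquist slice of Kerr$(m_2,a_2)$ outside a compact set, whose maximal development has the following properties.*

1. *$\Sigma_0$ does not meet the black hole region.*
2. *The future of $\Sigma_0$ contains an isometric copy of an exterior one-sided neighbourhood of a segment of the Kerr$(m_1,a_1)$ horizon, of any prescribed length in advanced time. The last sphere of this segment is the outermost marginally outer trapped surface of a Cauchy surface.*
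3. *From a later advanced time on, the event horizon and its exterior are exactly those of Kerr$(m_2,a_2)$.*

The area condition is optimal for null gluing. By Raychaudhuri's equation, a vacuum null hypersurface ending on a Kerr horizon has nondecreasing area, while coordinate spheres outside the first horizon have area greater than $A(m_1,a_1)$.

For instance, a Schwarzschild black hole of mass $m_1$ can become an extremal Kerr black hole of any mass $m_2>\sqrt2\,m_1$. A rotating black hole can also be spun down completely, with arbitrarily small gain of area.

### Previous results and what is new

*Spacelike gluing.* The method of Corvino, Corvino–Schoen and Chruściel–Delay [Co, CS, CD] is perturbative and is obstructed by Killing initial data (KIDs). Czimek–Rodnianski [CR] and Mao–Oh–Tao [MOT] overcame this obstruction near flat data, using quadratic effects. General linear solution operators with controlled support are given in [IMOT]. Theorem 1 needs neither smallness nor the absence of KIDs.

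*Weak limits.* Burnett [Bu] conjectured that weak limits of vacuum spacetimes are the solutions of the Einstein–massless Vlasov system. Approximation by vacuum solutions is known for small data [HL, To], and for two null dusts adapted to a double null foliation [LR]. Theorem 1 proves both directions of the corresponding statement for the constraints, for large data, apart from the borderline case $\mu\equiv|J|$. It makes no claim about the evolutions.

*Null gluing.* The theory of [ACR, CR] is $C^2$ and perturbative. Kehle and Unger disproved the third law of black hole thermodynamics with charged matter [KU1], and obtained $C^2$ vacuum collapse to Kerr with $a\ll m$ [KU2]. In [KU2] they asked which spheres can be glued and how to spin a black hole up and down, and they conjectured that the third law fails in vacuum. Theorem 2 answers their first question up to boundary cases and a thin collar.

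Five-dimensional vacuum violations of the third law were found numerically in [CGRS]. The recent preprint [E] treats gluing to extremal Kerr and the vacuum third law, so I claim no priority for the failure of that law. I have not been able to compare the statements of [E] in detail with Theorem 3, and nothing from it is used. Theorem 3 is intended to add $C^\infty$ regularity, an arbitrary initial subextremal spin, and the optimal range of parameters.

*Borrowed ideas.* Decomposition into elementary waves goes back to Nash [N]. The single-phase oscillation in §4 is of the kind used in [LR], and solving backwards from the horizon follows [KU1, KU2]. Lemma 5.1 is a variant of the genericity results of [BCS].

## 2. The constraint map

### 2.1 A semilinear form

Fix a smooth background metric with connection $\nabla$. Let $\rho$ be the ratio of $dV_g$ to the background volume. We use the variables and the constraint map
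$$x=(G,\pi)=\Big(\rho^2g^{-1},\ \rho\,\big(k-(\operatorname{tr}k)g\big)^{\sharp\sharp}\Big),\qquad \Phi(x)=(\rho^2\mu,\rho J).$$
This change of variables is pointwise invertible and preserves weak convergence.

The second-order terms of $\rho^2R_g$ and of $-\nabla_i\nabla_jG^{ij}$ are both $\rho^2(g^{ik}g^{jl}-g^{ij}g^{kl})\partial_i\partial_jg_{kl}$. Also $\rho J^i=\nabla_j\pi^{ij}+C^i_{jk}\pi^{jk}$, where $C$ is the difference of the two connections. Hence
$$\Phi(x)=Px+\mathcal Q_G(\nabla G,\pi)+\mathcal Q^0(G),\qquad Px=\big(-\tfrac12\nabla_i\nabla_jG^{ij},\ \nabla_j\pi^{ij}\big).\tag{2.1}$$
Here $\mathcal Q_G$ is a quadratic form. Its coefficients and $\mathcal Q^0$ are smooth functions of $G$ and of the point.

When working near given data, we take their metric as background. Let $\xi\ne0$, and let $H,\sigma$ be symmetric tensors with
$$H(\xi,\xi)=0,\qquad \sigma(\xi,\cdot)=0.\tag{2.2}$$
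Let $-2e$ and $\mathring\sigma$ be the trace-free parts of $H|_{\xi^\perp}$ and $\sigma|_{\xi^\perp}$. Then
$$\mathcal Q_G(\xi\otimes H,\sigma)=-\Big(\tfrac12|\xi|^2|e|^2+\tfrac12|\mathring\sigma|^2,\ \langle e,\mathring\sigma\rangle\,\xi\Big).\tag{2.3}$$

To check this, write $H=(\operatorname{tr}h)g-h$, where $h$ is the corresponding variation of $g$. By (2.2), $h|_{\xi^\perp}=2e$. Take a flat background, $\xi=dz$, and a metric
$$\alpha(z)^2dz^2+\exp(2ze)_{AB}\big(dy^A+\beta^A(z)dz\big)\big(dy^B+\beta^B(z)dz\big)$$
that is Euclidean at $z=0$ and has derivative $h$ there. It has $G^{zz}\equiv1$ and scalar curvature $-|e|^2$ at $z=0$. This gives the first term of (2.3). The other two follow from
$$|\sigma|^2-\tfrac1{n-1}(\operatorname{tr}\sigma)^2=|\mathring\sigma|^2,\qquad C^i_{jk}\sigma^{jk}=-\tfrac12\xi^i\langle h,\sigma\rangle .$$

### 2.2 Solving with prescribed support

For $s\in\mathbb R$ and $1<p<\infty$, let $W^{s,p}$ be the Bessel potential space, and put $X^{s,p}=W^{s+2,p}\times W^{s+1,p}$. Let $\Omega$ be a domain as in Theorem 1. A subscript $\Omega$ denotes the elements supported in $\overline\Omega$. The space $C_c^\infty(\Omega)$ is dense among them.

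We use Bogovskii's operators [CM, §3]. If $D\subset\mathbb R^n$ is bounded and starlike with respect to a ball, there are operators $\mathsf B^i$, bounded from $W^{s,p}_D$ to $W^{s+1,p}_D$ for all $s,p$, such that $\partial_i\mathsf B^if=f-\beta\int f$ for a fixed $\beta\in C_c^\infty(D)$.

**Lemma 2.1.** *There is an operator $\mathsf S_0$ such that, for all $s,p$, the maps $\mathsf S_0:W^{s,p}_\Omega\to X^{s,p}_\Omega$ and $P\mathsf S_0-I:W^{s,p}_\Omega\to W^{s+1,p}_\Omega$ are bounded. If $x$ is smooth, $p>2n$, $f\in W^{-1,p}_\Omega$, and $\Phi(x+\mathsf S_0f)$ is smooth near $\overline\Omega$, then $f$ is smooth.*

*Proof.* On a starlike coordinate domain put $F^{\alpha,jk}=\mathsf B^{(j}\mathsf B^{k)}f^\alpha$ for $0\le\alpha\le n$, and
$$G^{ij}=-2F^{0,ij},\qquad \pi^{ij}=\partial_k\big(F^{i,jk}+F^{j,ik}-F^{k,ij}\big).$$
This inverts the principal part of $P$ modulo a smoothing operator. Cover $\overline\Omega$ by charts meeting $\Omega$ in starlike domains, split $f$ by a partition of unity, and sum.

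For the last claim, put $q=\Phi-P$. Modulo smooth functions,
$$f=-(P\mathsf S_0-I)f-\big[q(x+\mathsf S_0f)-q(x)\big].$$
The right side lies in $L^{p/2}$. If $f\in W^{m,p/2}$ for an integer $m\ge0$, the right side lies in $W^{m+1,p/2}$, because that space is an algebra. ∎

**Lemma 2.2.** *Let $x$ be smooth near $\overline\Omega$, let $Y=W^{s,p}_\Omega$, and let $\mathcal L=D\Phi(x)+V$. Here either $V=0$, or $s=-1$ and $V$ is an $L^\infty$ multiplication operator acting on the $G$-component. For any nonempty open $U\subset\Omega$ there are bounded operators $\mathsf S:Y\to X^{s,p}_\Omega$ and $\Pi:Y\to Y$ with*
$$\mathcal L\mathsf S+\Pi=I,\qquad \Pi\mathcal L=0,\qquad \mathsf S=\mathsf S_0\mathsf A+\mathsf A'.$$
*The operator $\mathsf A$ is bounded on $Y$. The operators $\mathsf A'$ and $\Pi$ have finite rank, with values in $C_c^\infty(\Omega)$ and $C_c^\infty(U)$ respectively. If $\mathcal L^*Z=0$ has no nonzero solution on $\Omega$, then $\Pi=0$.*

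We call the solutions of $\mathcal L^*Z=0$ KIDs.

*Proof.* The operator $\mathcal L\mathsf S_0-I$ is compact on $Y$. So the range of $\mathcal L$ is closed and of finite codimension, and its annihilator consists of KIDs $Z=(Z_0,Z_i)$.

The KID equations express $\nabla^2Z_0$ linearly in $(Z,\nabla Z)$ with bounded coefficients, and $\nabla_{(i}Z_{j)}$ linearly in $Z$ with smooth coefficients. Differentiating the latter equation and permuting indices gives $\nabla^2Z_i$. Hence $\mathcal Z=(Z,\nabla Z)$ solves
$$\nabla\mathcal Z=\mathsf C\,\mathcal Z\tag{2.4}$$
with $\mathsf C$ bounded. By Sobolev bootstrapping $\mathcal Z$ is locally Lipschitz. By Gronwall's inequality, a KID vanishing on $U$ vanishes identically.

Choose $c_i\in C_c^\infty(U)$ dual to a basis $Z^i$ of the annihilator, and put $\Pi f=\sum\langle Z^i,f\rangle c_i$. By density there is a finite-dimensional $F\subset C_c^\infty(\Omega)$ such that $(f,y)\mapsto\mathcal L(\mathsf S_0f+y)$ maps $Y\times F$ onto $\ker\Pi$. Its kernel is finite-dimensional, so it has a bounded right inverse. Compose this inverse with $I-\Pi$. ∎

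When $V=0$, (2.4) shows that KIDs are smooth up to $\partial\Omega$. It also shows that normalised KIDs of a sequence of data converging in $C^3(\overline\Omega)$ subconverge to a nonzero KID of the limit.

### 2.3 Waves

Put $\ell(\xi)=(|\xi|^2,|\xi|\xi)$, a future null vector. Let $a$ be smooth and supported in a small ball on which $d\psi\ne0$. Since $n\ge3$, that ball carries a smooth symmetric tensor $e$ with
$$\operatorname{tr}e=0,\qquad e(d\psi,\cdot)=0,\qquad |e|^2=2.$$
This is a TT symbol in the sense of [D]. Define
$$w_\lambda[a,\psi]=\big(-2\lambda^{-1}ae\sin\lambda\psi,\ |d\psi|\,ae\cos\lambda\psi\big)+\big(\lambda^{-2}H'\cos\lambda\psi,\ \lambda^{-1}\sigma'\sin\lambda\psi\big).$$
Applied to the first pair, $P$ gives $F\cos\lambda\psi+O(\lambda^{-1})$, with $F=(F^0,F^i)$ linear in $(a,da)$. Choose $H',\sigma'$, linear in $F$, with $\frac12H'(d\psi,d\psi)=-F^0$ and $\sigma'^{ij}\partial_j\psi=-F^i$. Then $Pw_\lambda=O(\lambda^{-1})$.

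The pointwise $C^1\times C^0$ size of $w_\lambda$ is at most $C|a||d\psi|+O(\lambda^{-1})$. By (2.3), its quadratic contribution to $\Phi$ is
$$-2a^2\cos^2(\lambda\psi)\,\ell(d\psi)+O(\lambda^{-1}).$$
Products of two waves tend weakly to zero if $|d\psi_i|\ne|d\psi_l|$ on their common support. For finitely many such waves we obtain
$$\Phi\Big(x+\sum_i w_\lambda[a_i,\psi_i]\Big)\ \rightharpoonup\ \Phi(x)-\sum_i a_i^2\,\ell(d\psi_i)\tag{2.5}$$
weak-$*$ in $L^\infty$, uniformly for amplitudes bounded in $C^3$. The condition on the $|d\psi_i|$ can always be arranged by rescalings $(a_i,\psi_i)\mapsto(a_i/c_i,c_i\psi_i)$ with constants $c_i>0$.

## 3. Proof of Theorem 1

**(a) Step 1: approximate solutions.** Put $T=\Phi(x)=(\mu,J)$ and $\mathbf n=(1,0)$. Fix $p>2n$ and $Y=W^{-1,p}_\Omega$.

Every point of the open unit ball lies inside a simplex inscribed in the sphere. So a smooth future timelike field is locally a combination, with positive smooth coefficients, of a frame $\ell(d\psi_0),\dots,\ell(d\psi_n)$.

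Choose such a frame for $\mathbf n$ near a point where $\mu>|J|$. Let $\eta$ be a cutoff supported there and equal to $1$ on a ball $U$. Choose $\tau>0$ so small that $T_1=T-\tau\eta^2\mathbf n$ still satisfies the dominant energy condition. For $c\in C_c^\infty(U)$ small in $C^3$,
$$\tau\eta^2\mathbf n-c=\eta^2(\tau\mathbf n-c)=\sum_{i=0}^n a_i(c)^2\ell(d\psi_i),$$
with amplitudes depending smoothly on $c$.

Let $\zeta_j\in C_c^\infty(\Omega)$ be cutoffs increasing to $1$. The field $T_1+\mathbf n/j$ is timelike. Using a quadratic partition of unity of multiplicity at most $n+1$, write $\zeta_j^2(T_1+\mathbf n/j)$ as a finite sum of terms $a^2\ell(d\psi)$, at most $(n+1)^2$ of which are nonzero at any point. Then $\sum|a||d\psi|$ is bounded independently of $j$.

Add the waves from both decompositions to $x$, with a sufficiently large frequency $\lambda_j$. By (2.5) we get smooth data $x_j(c)$, equal to $x$ outside $\Omega$ and continuous in $c$, such that, uniformly in $c$:

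- $x_j(c)$ is bounded in $C^1\times C^0$ on $\overline\Omega$ and converges weakly to $x$;
- $\|x_j(c)-x_j(0)\|_{C^1\times C^0}\le C\|c\|_{C^3}$;
- $\Phi(x_j(c))$ is bounded in $L^\infty$ and converges to $c$ in $Y$.

**Step 2: the limiting linearisation.** The operators $D\Phi(x_j(0))-P$ have bounded coefficients, which converge weak-$*$ along a subsequence. The coefficients of the variations of $\nabla G$ and $\pi$ are linear in $(\nabla G_j,\pi_j)$, so they converge to those of $D\Phi(x)$.

The limit operator is therefore $\mathcal L=D\Phi(x)+V$, with $V$ as in Lemma 2.2. Since $L^p_\Omega$ embeds compactly in $Y$, we have $D\Phi(x_j(0))y\to\mathcal Ly$ in $Y$, uniformly for $y$ in compact subsets of $X^{-1,p}_\Omega$. Take $\mathsf S$ and $\Pi$ from Lemma 2.2 for $\mathcal L$ and $U$.

**Step 3: exact solutions.** For $\|f\|_Y\le\delta$, with $\delta$ small, put
$$F_j(f)=f-\Phi\big(x_j(\Pi f)+\mathsf Sf\big).$$
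The operator $I-P\mathsf S=\Pi+(\mathcal L-P)\mathsf S$ maps $Y$ boundedly to $L^p$. By (2.1), $\|F_j(f)\|_{L^{p/2}}\le C_0$, with $C_0$ independent of $j$ and of small $\delta$. The set
$$\mathcal C_\delta=\{f\in Y:\ \|f\|_Y\le\delta,\ \|f\|_{L^{p/2}}\le C_0\}$$
is convex and compact in $Y$.

Near our data, the map $\Phi-P$ has uniformly bounded second derivatives from $X^{-1,p}$ to $L^{p/2}$. So Taylor's formula gives, uniformly on $\mathcal C_\delta$ and in the norm of $Y$,
$$F_j(f)=f-\Pi f-\mathcal L\mathsf Sf+O(\delta^2)+o(1)=O(\delta^2)+o(1)\qquad(j\to\infty).$$
For small $\delta$ and large $j$, the continuous map $F_j$ preserves $\mathcal C_\delta$. Schauder's theorem gives a fixed point $f$. The data $x_j(\Pi f)+\mathsf Sf$ are vacuum, equal $x$ outside $\Omega$, and are smooth by Lemma 2.1.

The identity $\mathcal L\mathsf S+\Pi=I$ also shows that $\mathsf A-I$ maps $Y$ boundedly to $L^p$. So $\mathsf Sf$ is bounded in $X^{0,p/2}\subset C^1\times C^0$. Letting $\delta\to0$ slowly as $j\to\infty$ proves (a).

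**(b)** Let vacuum data $x_j$ converge weakly to $x$, and put $W_j=(\nabla(G_j-G),\pi_j-\pi)$. By (2.1), $-\mathcal Q_G(W_j)\rightharpoonup\Phi(x)$.

The quantity $P(x_j-x)$ is locally bounded, and the first component of $W_j$ is a gradient. Thus $W_j$ satisfies first-order differential constraints with right sides compact in $H^{-1}_{\rm loc}$. Their wave cone consists of the pairs $(\xi\otimes H,\sigma)$ satisfying (2.2).

By compensated compactness [Ta], a quadratic form with continuous coefficients that is nonnegative on the wave cone has nonnegative weak limits along such a sequence. By (2.3), $-\mathcal Q_G$ takes values in the convex cone $\{\mu\ge|J|\}$ on the wave cone. Hence $\Phi(x)$ lies in this cone. ∎

## 4. Removing the Ricci tensor on a null hypersurface

Let $N=[v_0,v_1]\times S^2$ be null, with $L=\partial_v$ and $\nabla_LL=\kappa L$. Its *null data* are $(\gamma,\kappa,\omega,\underline\chi)$. A prime denotes $\partial_v$. We have $\chi=\frac12\gamma'$, and we write $\theta=\operatorname{tr}\chi$ and $\underline\theta=\operatorname{tr}\underline\chi$. The null structure equations [GJ] give $\mathcal R=\operatorname{Ric}|_{TN}$:
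$$\begin{aligned}
\mathcal R_{vv}&=-\theta'+\kappa\theta-|\chi|^2,\\
\mathcal R_{v\,\cdot}&=\omega'+\theta\omega-d\kappa+\operatorname{div}\chi-d\theta,\\
\tfrac12\mathcal R|_{TS^2}&=\underline\chi'+(\kappa+\tfrac12\theta)\underline\chi+\tfrac12\underline\theta\chi-\chi\cdot\underline\chi-\underline\chi\cdot\chi+E(\gamma,\omega).
\end{aligned}\tag{4.1}$$
Dots denote matrix products, $d$ is angular, and
$$E(\gamma,\omega)=\tfrac12K_\gamma\,\gamma-\operatorname{Sym}\nabla\omega-\omega\otimes\omega ,$$
where $K_\gamma$ is the Gauss curvature.

Arbitrary smooth null data are induced on $r=0$ by the metric
$$2\,dv\,dr-2r\kappa\,dv^2-4r\,\omega\,dv+\gamma-2r\underline\chi .$$
They determine $\nabla_XY$ for $X,Y$ tangent to $N$. So a change of the foliation of $N$ acts locally and invertibly on null data, and $\mathcal R$ transforms as a tensor.

After linear reparametrisation of the pieces, $\mathsf s_0\prec\mathsf s_1$ means that $\mathsf s_0$ and $\mathsf s_1$ are joined by piecewise smooth null data, with continuous sphere data and with $\mathcal R>0$ on each closed piece. The relation is transitive. It is open, because the data can be perturbed near either end.

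Equations (4.1) can be solved for prescribed $\mathcal R$. Given $\tilde\gamma$ and $\kappa$, put $\gamma=\phi^2\tilde\gamma$. The first equation becomes
$$2\phi''+2(\tilde\theta-\kappa)\phi'+\big(\tilde\theta'-\kappa\tilde\theta+|\tilde\chi|^2+\mathcal R_{vv}\big)\phi=0.\tag{4.2}$$
As long as $\phi>0$, the other two are successive linear ODEs for $\omega$ and $\underline\chi$. We use the following consequence of Gronwall's inequality and the Arzelà–Ascoli theorem.

$(*)$ Suppose the coefficients and sources of a linear ODE in $v$ converge weakly, and each of their angular derivatives is uniformly bounded. Then the solutions with fixed final values converge uniformly, together with all angular derivatives.

Solving backwards with $\mathcal R=\varepsilon(dv^2+\gamma)$ in place of $0$, and applying $(*)$, proves the converse assertion of Theorem 2.

**Proposition 4.1.** *Let $\mathsf s_0\prec\mathsf s_1$. Smooth vacuum null data on $[0,v_1]$ starting at $\mathsf s_1$ extend to smooth vacuum null data on some $[v_0,v_1]$, $v_0<0$, starting arbitrarily close to $\mathsf s_0$.*

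*Proof.* **Smoothing.** Attach piecewise smooth data on $[v_0,0]$ realising $\mathsf s_0\prec\mathsf s_1$, with Ricci tensor $\mathcal R_0>0$. On an interval of length $\delta$ to the left of each break point, interpolate with a cutoff between $(\gamma,\kappa)$ and a smooth extension of the next piece. Since $\gamma$ is $C^1$ in $v$, the resulting smooth $\tilde\gamma$ has $\tilde\gamma''$ bounded uniformly in $\delta$.

Solve backwards with $\mathcal R=\zeta(v)^2\mathcal R_0$, where $\zeta$ is a cutoff supported in $(v_0,0)$ away from the break points. By $(*)$, the sphere data at $v_0$ tend to $\mathsf s_0$ as $\delta\to0$ and $\zeta\to1$. Fix such smooth data.

**Decomposition.** A positive definite form on $\mathbb R^3$ is a combination, with positive coefficients, of six squares $\xi_i^2$ forming a basis of the symmetric forms. After a small perturbation and rescaling, $\xi_i(\partial_v)=1$.

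At a given point, each $\xi_i$ is the differential of a function $\psi=v+\eta(v)h(\vartheta)$. Here $\eta\in C_c^\infty(v_0,0)$ equals $1$ near $\operatorname{supp}\zeta$, and $h\in C^\infty(S^2)$ is so small in $C^0$ that $\partial_v\psi>0$. A quadratic partition of unity now gives a finite sum
$$\mathcal R=\sum_i a_i^2\,d\psi_i^2,$$
where each $a_i$ is smooth with small support in $(v_0,0)\times S^2$.

**Removing one term.** Pass to the foliation by $\psi_1$, so that the first term is $a^2dv^2$. Near $\operatorname{supp}a$, choose a trace-free $\gamma$-self-adjoint endomorphism $e$ with $\operatorname{tr}e^2=2$. Keep $\kappa$, and put
$$\tilde\gamma=\gamma\big(\exp(2\lambda^{-1}a\sin(\lambda v)\,e)\,\cdot\,,\cdot\big).$$
The area form is unchanged, so $\tilde\theta=\theta$. Moreover
$$\tilde\chi=\chi+a\cos(\lambda v)\,\gamma e+O(\lambda^{-1}),\qquad |\tilde\chi|^2\rightharpoonup|\chi|^2+a^2.$$

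Solve backwards with prescribed Ricci tensor $\mathcal R-a^2dv^2$. The last coefficient in (4.2) is then $|\tilde\chi|^2-|\chi|^2-a^2$. By $(*)$, $\phi\to1$ and $\phi'\to0$. So $\gamma_\lambda\to\gamma$ uniformly and $\chi_\lambda\rightharpoonup\chi$ boundedly, with all angular derivatives.

The other two equations in (4.1) involve $\chi_\lambda$ and its angular derivatives only linearly. Hence $(*)$ gives $\omega_\lambda\to\omega$, and then $\underline\chi_\lambda\to\underline\chi$. Near $v_0$ we have $a=0$, so $\chi_\lambda\to\chi$ strongly there. Nothing changes for $v\ge0$.

Fix a large $\lambda$. The new data are smooth, with Ricci tensor exactly $\sum_{i\ge2}a_i^2d\psi_i^2$. Repeat for the remaining terms. ∎

## 5. Proof of Theorem 2

Proposition 4.1 gives no control of higher transversal derivatives at $v_0$. We absorb them in a thin spacelike layer, which is small in a low Sobolev norm. Fix
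$$p=8,\qquad s=\tfrac1{16},\qquad X=X^{s,p}.$$
On compact sets, $X$ embeds in $C^1\times C^0$ and in $H^{2+s}\times H^{1+s}$. Let $\Omega\subset B$ be the interior of a collar of $\partial B$.

**Lemma 5.1.** *Smooth vacuum data $x$ near $B$ can be approximated, in any $C^m$, by smooth vacuum data near $B$ that equal $x$ on $B\setminus\overline\Omega$ and have no nonzero KIDs on $\Omega$.*

*Proof.* Apply Lemma 2.2 with $\mathcal L=D\Phi(x)$ and $Y=W^{-1,2}_\Omega$. For a wave $w_\lambda$ supported in $\Omega$, put $\hat w_\lambda=w_\lambda-\mathsf S\mathcal Lw_\lambda$. It lies in $\ker\mathcal L$, and it is smooth because $\mathcal L\mathsf S_0-I$ gains a derivative. Since $\mathcal Lw_\lambda$ is bounded and weakly null, $\hat w_\lambda-w_\lambda\to0$ in $H^1\times L^2$.

On a small ball in $\Omega$, take four phases with distinct $|d\psi_i|$ such that the $\ell(d\psi_i)$ form a frame. Take an amplitude $a\not\equiv0$ supported there, and put $y_\lambda=\sum_i\hat w_\lambda[a,\psi_i]$. For any amplitude $b$ in the same ball, §2.3 gives
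$$D^2\Phi(x)\big(y_\lambda,\hat w_\lambda[b,\psi_i]\big)\rightharpoonup-2ab\,\ell(d\psi_i),$$
with a uniform $L^1$ bound.

It follows that, for large $\lambda$, no nonzero KID $Z$ of $x$ satisfies
$$\langle Z,D^2\Phi(x)(y_\lambda,y')\rangle=0\quad\text{for all smooth }y'\in\ker\mathcal L\text{ supported in }\overline\Omega.\tag{5.1}$$
Indeed, a limit of such normalised KIDs would vanish where $a\ne0$, contradicting (2.4). Fix such a $\lambda$ and put $y=y_\lambda$.

Enlarge $\Omega$ outwards, across $\partial B$, to $\Omega'$. Take $\mathsf S',\Pi'$ from Lemma 2.2 on $\Omega'$, with $U=\Omega'\setminus B$ and a high Sobolev index. The implicit function theorem solves
$$\Phi(x+\varepsilon y+\mathsf S'f)+\Pi'f=0$$
with $f=O(\varepsilon^2)$. The resulting data $x_\varepsilon=x+\varepsilon y+O(\varepsilon^2)$ are smooth by Lemma 2.1, and vacuum near $B$.

Suppose they have normalised KIDs $Z_\varepsilon$ on $\Omega$ along a sequence $\varepsilon\to0$. Divide the identity $\langle Z_\varepsilon,D\Phi(x_\varepsilon)y'\rangle=0$ by $\varepsilon$ and pass to the limit. This gives (5.1) for a nonzero KID of $x$, a contradiction. ∎

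**Lemma 5.2.** *Let $x_*$ be smooth and vacuum near $B$, with no nonzero KIDs on $\Omega$. Let $\tau$ be its outward signed distance from $\partial B$. Consider smooth vacuum data $x$ on any exterior collar $\{0\le\tau<\delta_0\}$.*

*If $(g,\partial_\tau g,k)|_{\partial B}$ is sufficiently close in $C^\infty(\partial B)$ to the corresponding jet of $x_*$, then $x$ extends to smooth vacuum data over $B$, equal to $x_*$ on $B\setminus\overline\Omega$ and as close to $x_*$ in $X(B)$ as prescribed. The required closeness does not depend on $\delta_0$ or on higher normal derivatives of $x$.*

*Proof.* Add to $x_*$ a fixed cutoff times the Taylor polynomial in $\tau$ of $x-x_*$, of degree $1$ for $G$ and degree $0$ for $\pi$. The result $x^\flat$ is close to $x_*$.

Extend $x$ smoothly to small negative $\tau$. With a cutoff $\eta$ equal to $1$ near $0$, put on $B$
$$x'=x^\flat+\eta(\tau/\delta)\,(x-x^\flat).$$
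We have $x-x^\flat=(O(\tau^2),O(\tau))$. So the last term is $O(\delta^{1/p})$ in $X^{0,p}$ and $O(\delta^{1/p-1})$ in $X^{1,p}$. By interpolation it is $O(\delta^{1/p-s})$ in $X$. Choose $\delta$, depending on $x$, so small that $x'$ is close to $x_*$ in $X(B)$.

The data $x'$ join $x$ smoothly, so $\Phi(x')$ is smooth and supported in $\overline\Omega$. It is small in $W^{s,p}(\Omega)$. It is therefore small in $W^{s,p}_\Omega$, because extension by zero is bounded for $0\le s<1/p$.

Take $\mathsf S$ from Lemma 2.2 at $x_*$, where $\Pi=0$. The map $f\mapsto f-\Phi(x'+\mathsf Sf)$ is a contraction of a small ball in $W^{s,p}_\Omega$. Its fixed point gives vacuum data, which are smooth across $\partial\Omega$ by Lemma 2.1. ∎

We use Luk's theorem [Lu]. Smooth data satisfying the vacuum constraints on two compact null segments issuing from a sphere have a unique smooth vacuum development in a double null strip along either segment. The width of the strip depends only on finitely many norms of the data.

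*Proof of Theorem 2.* By Lemma 5.1 and the openness of $\prec$, we may assume that $x_*$ has no nonzero KIDs on $\Omega$. Prolong $N_1$ slightly to the future, and parametrise it by $0\le v\le v_1$. By Proposition 4.1, extend its data backwards to vacuum data on $N=[v_0,v_1]\times S^2$, whose first sphere $S$ has data very close to $\mathsf s_0$.

**The past side.** Apply Luk's theorem backwards in time, to $N$ and to the other past-directed null hypersurface from its last sphere in the given spacetime. We get a smooth vacuum strip
$$\mathcal W=\{-u_0\le u\le0,\ v_0\le v\le v_1\},\qquad N=\{u=0\}.$$
By uniqueness it agrees with the given spacetime for $v\ge0$. It induces our $\omega$ and $\underline\chi$ on $N$, because they solve the same ODEs with the same final values.

**The interior.** Choose a spacelike collar $C\subset\mathcal W$ leaving $S$ in the direction $L-\underline L$, using the boost in which the data of $S$ are close to $\mathsf s_0$. The normal-normal component of its second fundamental form at $S$ can be prescribed freely; take that of $x_*$. The rest of $(g,\partial_\tau g,k)|_S$ is determined by the sphere data.

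Lemma 5.2 now gives smooth vacuum data on $B\cup C$, arbitrarily close to $x_*$ in $X(B)$. Let $\mathcal D$ be their maximal development. By uniqueness for the Cauchy problem, $\mathcal D$ and $\mathcal W$ agree near $S$ to the future of $C$. There the optical functions $u,v$ extend smoothly across $u=0$ in $\mathcal D$.

**The future side.** Fix small $\delta,u_1>0$. Apply Luk's theorem forwards to
$$\{u=-\varepsilon,\ v_0+\delta\le v\le v_1\}\subset\mathcal W,\qquad \{v=v_0+\delta,\ -\varepsilon\le u\le u_1\}\subset\mathcal D.$$
These data are uniformly smooth as $\varepsilon\to0$. So for small $\varepsilon$ the resulting smooth strip extends beyond $u=0$. By uniqueness it agrees with $\mathcal W$ for $u\le0$, and with $\mathcal D$ for $v$ near $v_0+\delta$. Attaching it to $\mathcal W$ and to a neighbourhood of $B$ in $\mathcal D$ gives the required spacetime. ∎

## 6. Which Kerr horizons can be reached

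**Proposition 6.1.** *Let $\mathsf s_2$ be the data of a coordinate section of a Kerr horizon of area $A_2$, possibly extremal. Then $\mathsf s_*\prec\mathsf s_2$ if $\mathsf s_*$ is either*

- *a round sphere in Minkowski space of area less than $A_2$; or*
- *a coordinate sphere outside, and sufficiently near, a subextremal Kerr horizon of area less than $A_2$.*

### 6.1 Two moves

The set $\mathcal A=\{\mathsf s:\mathsf s_*\prec\mathsf s\}$ is open. Call sphere data *untrapped* if $\theta>0$ and $\underline\chi$ is negative definite. Call a pair $(\gamma,\omega)$ *accessible* if it underlies an untrapped element of $\mathcal A$.

If $\mathsf s_*$ is untrapped, there are accessible pairs arbitrarily close to its own. To find them, solve (4.1) for a short time with any $\mathcal R>0$.

**Lemma 6.2.** *If $(\gamma,\omega)$ is accessible, then $\mathcal A$ contains all $(\gamma,\chi,\omega,\underline\chi)$ with $\|\theta\|_\infty\|\underline\chi\|_\infty$ sufficiently small.*

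*Proof.* Let $(\gamma,\chi_0,\omega,\underline\chi_0)\in\mathcal A$ be untrapped. After boosting the target, we have $\theta<\theta_0$ and $\underline\chi>\underline\chi_0$.

On $[-\delta,0]$ take $\kappa=0$, keep $\omega$ fixed, and interpolate the two second fundamental forms linearly, with final metric $\gamma$. As $\delta\to0$,
$$\delta\,\mathcal R\to(\theta_0-\theta)\,dv^2+2(\underline\chi-\underline\chi_0)>0.$$
The data at $-\delta$ tend to the given element of the open set $\mathcal A$. ∎

**Lemma 6.3.** *Let $(\gamma_v,\omega_v)$, $0\le v\le1$, be a smooth path with $\theta>0$ and $E>0$. If its first pair is accessible, so is its last.*

*Proof.* Take $\kappa=\Lambda$, a large constant, and $\underline\chi=-\Lambda^{-2}\gamma$. Then
$$\mathcal R_{vv}=\Lambda\theta+O(1),\qquad \mathcal R_{v\,\cdot}=O(1),\qquad \mathcal R|_{TS^2}=2E+O(\Lambda^{-1}),$$
so $\mathcal R>0$. The first sphere lies in $\mathcal A$ by Lemma 6.2, and the last is untrapped. ∎

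Kerr horizon sections have $\theta=0$. By Lemma 6.2, it suffices to show that their pairs are accessible.

### 6.2 The Kerr pairs

Use coordinates $z=\cos\vartheta$ and $\phi$ on $S^2$. For $0\le t\le1$ and $b\in\mathbb R$ put
$$\Gamma=1+tz^2,\qquad Q=\frac{(1+t)(1-z^2)}{\Gamma},\qquad \gamma_t=\frac{dz^2}{Q}+Q\,d\phi^2,$$
$$\nu=\frac Q\Gamma\,d\phi,\qquad \omega_{t,b}=\tfrac12\,d\log\Gamma+b\,\nu .$$
The $\gamma_t$ are smooth metrics with the same area form. For every constant $R>0$,
$$E(R^2\gamma_t,\omega_{t,b})=\frac{1-t^2}{2\Gamma^2}\,\gamma_t+(t-b^2)\,\nu^2.\tag{6.1}$$

Indeed, $E$ is invariant under constant scalings of $\gamma$. Put $f=\sqrt\Gamma$. Since $Q\,d\phi$ is dual to a Killing field, $E=\frac12K\gamma_t-f^{-1}\nabla^2f-b^2\nu^2$. We have
$$K=-\tfrac12Q_{zz},\quad \nabla^2f=\tfrac12Q_zf_z\,\gamma_t+f_{zz}\,dz^2,\quad Q_z=-\frac{2(1+t)^2z}{\Gamma^2},\quad \frac{f_z}{f}=\frac{tz}\Gamma,\quad \frac{f_{zz}}f=\frac t{\Gamma^2}.$$
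Therefore
$$\frac K2-\frac{Q_zf_z}{2f}=\frac{(1+t)^2(1-tz^2)}{2\Gamma^3}=\frac{1-t^2}{2\Gamma^2}+\frac{tQ}{\Gamma^2},$$
and (6.1) follows from $Q\gamma_t-dz^2=\Gamma^2\nu^2$.

Scale Kerr so that $r_+=1$, and put $t=a^2$. In ingoing coordinates,
$$\mathbf g=-\frac{\Delta}{\varrho^2}\alpha_1^2+2\,dr\,\alpha_1+\varrho^2d\vartheta^2+\frac{\sin^2\vartheta}{\varrho^2}\alpha_2^2,$$
where
$$\Delta=(r-1)(r-t),\quad \varrho^2=r^2+tz^2,\quad \alpha_1=dv-a\sin^2\vartheta\,d\varphi,\quad \alpha_2=(r^2+t)\,d\varphi-a\,dv.$$
The horizon generator $L=\partial_v+\frac a{1+t}\partial_\varphi$ is Killing, so $\iota_XdL^\flat=2\omega(X)L^\flat$ for $X$ tangent to a section. This gives
$$2\omega=d\log\Gamma+\frac{1-t}{\Gamma}\,\alpha_1-\frac{2a\sin^2\vartheta}{\Gamma^2}\,\alpha_2 .$$
Set $\phi=-\varphi$ and restore the scale. The Kerr pairs of area $4\pi R^2$ are
$$\big(R^2\gamma_t,\ \omega_{t,a}+a\kappa_tQ\,d\phi\big),\qquad t=a^2\in[0,1],\qquad \kappa_t=\frac{1-t}{2(1+t)}.\tag{6.2}$$

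For these pairs, (6.1) gives, in the $\gamma_t$-orthonormal frame along $\partial_z,\partial_\phi$,
$$E=\frac{1-t}{2\Gamma^2}\begin{pmatrix}1+t&-atz(1-z^2)\\-atz(1-z^2)&1+t-t(1-z^2)(2+\kappa_t\Gamma)\end{pmatrix}.$$
Since $\kappa_t\Gamma\le\frac{1-t}2$, the lower right entry of the matrix is at least $\frac{1-t}2+2tz^2$. The square of the off-diagonal entry is at most $tz^2$. Hence $E>0$ on every subextremal Kerr horizon.

On such a horizon, (4.1) reduces to $\kappa\underline\chi=-E$ with $\kappa>0$. So $\underline\chi<0$ on all nearby coordinate spheres. Those with $r>r_+$ also have $\theta>0$, because their area density $\big((r^2+a^2)^2-\Delta a^2\sin^2\vartheta\big)^{1/2}$ increases with $r$. Thus in both cases of Proposition 6.1, $\mathsf s_*$ is untrapped, and its pair equals or is close to a pair (6.2) with $t<1$.

### 6.3 Proof of Proposition 6.1

Consider the pairs (6.2) with $t<1$, and the pairs $(R^2\gamma_t,\omega_{t,b})$ with $b^2\le t<1$. All have $E>0$. Both families are connected, and both contain the round pairs.

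Any two of these pairs, the second with larger $R$, can therefore be joined by a smooth path with $E>0$ and $\theta=2R'/R>0$. These inequalities survive small perturbations of the starting pair. By Lemma 6.3, any fixed pair in either family whose area exceeds the initial area is accessible. In the second case of the proposition, this holds once $\mathsf s_*$ is close enough to the horizon. This settles subextremal targets.

The extremal pair is $(R^2\gamma_1,\omega_{1,1})$. It has $E=0$ and needs one more step. For small constants $\eta,\varepsilon>0$ and $-1\le v\le0$, put
$$t=1+\varepsilon\eta v,\qquad b=1+\varepsilon\big(v+\tfrac12v^2\big),\qquad \gamma=R^2e^{-\varepsilon v^2/2}\gamma_t,\qquad \omega=\omega_{t,b}.$$
Then $\theta=-\varepsilon v$. Take $\kappa=\frac12\theta\log\Gamma$, so that $\theta\omega-d\kappa=\theta b\nu$.

From here on, $\Gamma$ and $\nu$ are evaluated at $t=1$. Since $b'+\theta=\varepsilon$, equations (4.1) and (6.1) give
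$$\mathcal R_{vv}=\varepsilon+O(\varepsilon^2),\qquad \mathcal R_{v\,\cdot}=\varepsilon(\nu+\eta q)+O(\varepsilon^2),\qquad E=\varepsilon E_1+O(\varepsilon^2).$$
Here $q=\big(\partial_t\omega_{t,1}+\frac12\operatorname{div}_{\gamma_t}\partial_t\gamma_t\big)\big|_{t=1}$ is a fixed smooth 1-form, and
$$E_1=-\eta v\,(\Gamma^{-2}\gamma_1-\nu^2)-(2v+v^2)\,\nu^2 .$$
Define
$$\Xi=\int_{-1}^0\big(2E_1-(\nu+\eta q)^2\big)\,dv=\eta\,\Gamma^{-2}\gamma_1+\big(\tfrac43-\eta\big)\nu^2-(\nu+\eta q)^2 .$$
Since $(\nu+\eta q)^2\le\frac76\nu^2+7\eta^2q^2$, the tensor $\Xi$ is positive definite for small $\eta$. Fix such an $\eta<\frac16$, and put
$$\underline\chi(v)=\frac\varepsilon2\int_{-1}^v\Big((\nu+\eta q)^2-2E_1+\tfrac12\Xi\Big)\,dv .$$
Then $\underline\chi(-1)=0$ and $\underline\chi(0)=-\varepsilon\,\Xi/4<0$. Moreover
$$\mathcal R=\varepsilon\Big((dv+\nu+\eta q)^2+\tfrac12\Xi\Big)+O(\varepsilon^2),$$
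which is positive definite for small $\varepsilon$.

At $v=-1$ we have $b^2=(1-\varepsilon/2)^2<t<1$, and the area is close to $A_2$. So this pair is accessible, and the sphere data at $v=-1$ lie in $\mathcal A$ by Lemma 6.2. Hence the data at $v=0$ lie in $\mathcal A$.

These have $\theta=0$ and $\underline\chi<0$. Since $\mathcal A$ is open, we may increase $\theta$ slightly. Thus the extremal pair is accessible. ∎

## 7. Proof of Theorem 3

We use two results of Bernal and Sánchez [BS] on globally hyperbolic spacetimes. Every smooth spacelike Cauchy surface is the zero level of a smooth Cauchy temporal function $t$. Every compact acausal spacelike hypersurface with boundary extends to such a Cauchy surface.

### 7.1 Stability of the past

Call vacuum data near a closed ball $B$ *past compact on $B$* if the past domain of dependence $D^-(B)$ is compact in their maximal development. Since $D^-(B)$ is connected, it then stays the same when the data are extended further. Flat data are past compact on round balls.

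**Lemma 7.1.** *If $x_*$ is past compact on $B$, it is past compact on slightly larger balls. All smooth vacuum data near $B$ that are sufficiently close to $x_*$ in $X(B)$ are past compact on $B$.*

*Proof.* Let $\mathbf g_*$ be the development of $x_*$, with Cauchy surface $\Sigma=\{t=0\}$. Past compactness means that, for some $T$, every point of $\{t=-T\}$ is joined to $\Sigma\setminus B$ by a timelike curve. Only a compact set of points needs checking. So the condition survives small enlargements of $B$, and $C^0$-small perturbations of $\mathbf g_*$ supported in a fixed compact set.

Let $x_j\to x_*$ in $X(B)$, with $x_j$ smooth and vacuum near $B$. Put $\sigma=2+s$. Restrict $x_j$ to a sufficiently small neighbourhood $B_j$ of $B$. Then extend it to $\Sigma$ so that $x_j-x_*$ is smooth, has fixed compact support, and tends to zero in $H^\sigma\times H^{\sigma-1}$. The constraints need hold only on $B_j$. We solve the reduced Einstein equations in wave map gauge with target $\mathbf g_*$.

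We use the theorem of Smith and Tataru [ST]; for the Einstein equations see also [KR]. It concerns quasilinear wave systems with scalar principal part on $\mathbb R^{1+3}$,
$$g^{\alpha\beta}(\phi)\,\partial_\alpha\partial_\beta\phi=q^{\alpha\beta}(\phi)\,\partial_\alpha\phi\,\partial_\beta\phi .$$
For $\sigma'>2$, a bound on the data in $H^{\sigma'}\times H^{\sigma'-1}$ gives a uniform existence time and a uniform bound on $\|\partial\phi\|_{L^2_tL^\infty_x}$. Our system has this form locally: adjoin the coordinates $y^\alpha$ as unknowns, and insert factors $\partial_0y^0=1$ in the lower-order terms. The local solutions patch by finite propagation speed.

Fix $2<\sigma'<\sigma$. On one time step, the $L^2_tL^\infty_x$ bound and the usual energy estimates propagate smoothness, boundedness in $H^\sigma$, and convergence to $\mathbf g_*$ in $H^1$. Interpolation gives convergence in $H^{\sigma'}$. So for large $j$ the next step has the same length.

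After finitely many steps we have smooth solutions $\mathbf g_j$ on $-T\le t\le0$. They converge uniformly to $\mathbf g_*$ and equal it outside a fixed compact set. By the first paragraph, $D^-(B)$ is compact for $\mathbf g_j$ when $j$ is large. It lies in the domain of dependence of $B_j$, where the gauge condition propagates and $\mathbf g_j$ is vacuum. ∎

### 7.2 Attaching a Kerr black hole

**Proposition 7.2.** *Let $x_*$ be past compact on $B$. Suppose its boundary data satisfy $\mathsf s_0\prec\mathsf s_2$, where $\mathsf s_2$ is a coordinate section of a Kerr horizon.*

*After an arbitrarily $X$-small change in a prescribed collar, the data on $B$ extend to complete smooth vacuum data on $\Sigma\cong\mathbb R^3$ with a Boyer–Lindquist end. In the maximal development, the outgoing null hypersurface from $\partial B$ lies on the event horizon. After a finite advanced time, this horizon and its exterior are exactly Kerr. Some smooth spacelike Cauchy surface $\Sigma_0$, equal to $\Sigma$ outside a compact set, misses the black hole region.*

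*Proof.* Carry out the proof of Theorem 2 with $N_1$ on the Kerr horizon. The new data are past compact on $B$ by Lemma 7.1.

**The slice.** Continue the collar $C$ inside $\mathcal W$ along $u=-\varepsilon(1+v-v_0)$, with $\varepsilon$ small. In the Kerr part, continue along a slice $v-r=\text{const}$ in ingoing Kerr coordinates, and then along a Boyer–Lindquist slice. All these pieces are spacelike. Their corners can be rounded, because the cone of future timelike conormals is convex. This defines $\Sigma$.

**The black hole region.** Let $\mathcal E$ be the part of $\mathcal W\cap\{u<0\}$ and of the Kerr exterior lying on or to the future of $\Sigma\setminus B$. Its null boundary $\mathcal H$ consists of $N$ followed by the Kerr horizon.

The last step in the proof of Theorem 2 applies with $v_1$ arbitrarily large. It extends the metric smoothly across any compact part of $\mathcal H$. Since $u$ and $v$ are monotone on causal curves, every past-inextendible causal curve in this extension reaches $\Sigma$. So the maximal development of $\Sigma$ contains $\mathcal E\cup\mathcal H$.

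A future timelike geodesic in $\mathcal E$ either reaches $\mathcal H\subset J^+(B)$ or is future complete in the Kerr exterior. Therefore $J^+(\Sigma)$ is the disjoint union of $\mathcal E$ and $J^+(B)$.

From each point of $\mathcal E\cap\mathcal W$, an outgoing null generator leads to the Kerr exterior, from which one can escape to infinity. So the black hole region is
$$\mathcal B=D^-(B)\cup J^+(B).\tag{7.1}$$

**The initial slice.** Write $\Sigma=\{t=0\}$. Choose a compact set $K\subset\{t<0\}$ with $D^-(B)\subset I^+(K)$. Widen the light cones slightly near the compact set $J^+(K)\cap\{t\le0\}$.

For the wider cones, the boundary of $J^+(K)\cup\{t\ge0\}$ is the graph over $\Sigma$ of a compactly supported Lipschitz function. This graph is uniformly spacelike for the original metric on the support of that function, and it misses $\mathcal B$. Mollifying it gives $\Sigma_0$. ∎

### 7.3 Conclusion

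**First black hole.** Apply Propositions 6.1 and 7.2 to a small flat ball and Kerr$(m_1,a_1)$. In the resulting spacetime, take an annulus $\{v-r=c,\ r_+\le r\le r_++1\}$ in the Kerr region, with $c$ as large as we wish. It is acausal, so it extends to a spacelike Cauchy surface $\Sigma'\cong\mathbb R^3$.

The horizon sphere $S_1=\{r=r_+\}$ bounds the ball $B_1=\mathcal B\cap\Sigma'$. By (7.1), the closed set $\mathcal B$ lies in the causal future of a compact set. Hence $D^-(B_1)=\mathcal B\cap J^-(\Sigma')$ is compact.

Let $B_2\supset B_1$ be the ball bounded by $\{r=r_2\}$, with $r_2$ slightly larger than $r_+$. By Lemma 7.1 the data are past compact on $B_2$. By Proposition 6.1, the data of $\partial B_2$ precede a section of the Kerr$(m_2,a_2)$ horizon.

**Second black hole.** Apply Proposition 7.2 to $B_2$, using a collar whose closure lies in $\{r>r_+\}$. We obtain Cauchy surfaces $\Sigma$ and $\Sigma_0$ of a new spacetime, which has properties 1 and 3 of Theorem 3.

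The data near $B_1$ are unchanged. So the new spacetime contains a neighbourhood of the old $D^-(B_1)$. In particular it contains the required segment of the first Kerr horizon, with its exterior neighbourhood.

It remains to show that $S_1$ is outermost in $\Sigma$. Let $O\subset\Sigma$ be a compact smooth domain with $\theta\le0$ on $\partial O$. Such a domain is invisible from null infinity (see [CGS, §6]), so $O\subset B_2$.

The spheres $r=\text{const}$ with $r_+<r\le r_2$ have $\theta>0$; in the collar this follows from $C^1\times C^0$ closeness. Suppose $O\not\subset B_1$. At a maximum of $r$ on $O\setminus B_1$, the surface $\partial O$ touches one of these spheres from inside. It then has $\theta>0$ at that point, a contradiction. ∎
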